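\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand\Fq{\mathbb F_q}
\newcommand\bF{\mathbb F}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\fm{\mathfrak m}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\coker{coker}

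\title[Density-one nonvanishing for superelliptic curves]{Density-one nonvanishing at the central point for superelliptic curves of degree $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite field $\Fq$ of characteristic $p\ge7$. We prove that $L(1/2,\chi_f)\neq0$ for $100\%$ of squarefree $f\in\Fq[t]$, where $\chi_f$ is a faithful character of the cover $y^{p-1}=f(t)$. The field is not assumed to be large. Unless $p$ is a Fermat prime, this family has none of the congruences that underlie the known density-one theorems for quadratic characters. We use a descent at the characteristic instead, based on Witt vector cohomology, Hecke operators and a Littlewood--Offord theorem for $p$-adic determinants. For the other degrees $d\ge3$ dividing $p-1$, we reduce the same statement to an upper bound for a count of vector bundles on the line.
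\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$ and $q\equiv1\pmod d$. Write $\cF_n$ for the set of squarefree polynomials of degree $n$ in $\Fq[t]$. For $f\in\cF_n$, let $C_f$ be the smooth projective curve $y^d=f(t)$, and let $\chi_f=(f/\cdot)_d$ be the power residue character, viewed as a complex character of order $d$. The zeros of $L(s,\chi_f)$ on the critical line are zeros of the zeta function of $C_f$. Central zeros do occur for cyclic covers of the line \cite{Li,DL}, so the analogue of Chowla's nonvanishing conjecture is statistical.

\begin{conjecture}\label{conj}
For fixed $d$ and $q$, the proportion of $f\in\cF_n$ with $L(1/2,\chi_f)=0$ tends to $0$ as $n\to\infty$.
\end{conjecture}

David, Florea and Lal\'in \cite{DFL} obtained a positive proportion of nonvanishing when $q\equiv1\pmod{2d}$. Ellenberg, Li and Shusterman \cite{ELS} showed for $d=2$ that the proportion of vanishing is small when $q$ is large. Kim extended their Hurwitz space method to every $d$.

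\begin{theorem}[{\cite{Kim}}]
Fix $d\ge3$, a prime power $q_0\equiv1\pmod d$, and $s\neq0,1$. There is $C_d>0$ such that, as $q$ runs through the powers of $q_0$,
$$\limsup_{\substack{n\to\infty\\ \gcd(n,d)=1\text{ or }d\mid n}}\frac{|\{f\in\cF_n: Z_{C_f}(q^{-s})=0\}|}{|\cF_n|}\ll q^{-C_d}.$$
\end{theorem}

\noindent This allows a positive density of central zeros over every individual field. Conjecture \ref{conj} itself was recently proved for $d=2$, by Koymans, Pagano and Shusterman \cite{KPS} when $q\equiv1\pmod 8$ and $n$ is odd, and by Shen \cite{Shen} in general. We know of no case with $d>2$ in the literature. Our main result gives one in every characteristic $p\ge7$.

\begin{theorem}[Corollary \ref{cor:main}]\label{thm:intro}
Let $p\ge7$ be prime, let $d=p-1$, and let $q$ be any power of $p$. Then
$$\lim_{n\to\infty}\frac{|\{f\in\cF_n: L(1/2,\chi_f)=0\}|}{|\cF_n|}=0.$$
\end{theorem}

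The first case is that of sextic characters over $\bF_7(t)$. For any other $d\ge3$ dividing $p-1$, Theorem \ref{thm:main} deduces Conjecture \ref{conj} from a hypothesis on vector bundles. We have not proved that hypothesis for $d<p-1$. We also treat only the central point, and we give no rate of convergence.

The proofs in \cite{KPS,Shen} follow Smith \cite{Smith} and start from the fact that all quadratic characters are congruent modulo $2$. If $d$ is not a prime power and $f/f'$ is nonconstant, then $\chi_f/\chi_{f'}$ has inertia of order $d$ at some place. Hence $\chi_f$ and $\chi_{f'}$ are congruent modulo no prime at all. This distinguishes the family $\cF_n$ from the much larger family of all characters of order $d$.

We find a substitute at the prime $p$. A central zero produces a solution of $Fx=Vx$ in the Witt vector cohomology of $C_f$. Modulo $V^m$, multiplying $f$ by primes $P_1,\dots,P_b$ changes this equation in a way that is described by finitely many data at the $P_i$, which we call markings. The central zero then forces a determinant over $\bZ_p[\sqrt p]/(\sqrt p)^m$ to vanish. Its matrix has one block of rows for each $P_i$, and modulo $\sqrt p$ it computes the cohomology of a vector bundle on the line.

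We do not determine the distribution of the markings. An entropy argument makes them nearly independent. They are not determined by their reductions modulo $\sqrt p$, because a transvection has no lift of order $p$ modulo $p\sqrt p$. This leaves a little randomness in each block, and many such blocks make the determinant nonzero with high probability.

Several ingredients are adapted from earlier work. The statistics of $p$-divisible groups of curves were introduced by Cais, Ellenberg and Zureick-Brown \cite{CEZ}, and Proposition \ref{prop:count} is related to the count of $a$-numbers in characteristic $3$ by Garton, Thunder and Weir \cite{GTW}. The computation with a transvection is modeled on Serre's lifting lemma \cite[IV.3.4]{Serre68}. The Ramsey argument in Section \ref{sec:LO} is due to Alon and Beigel \cite{AB}. Lemma \ref{lem:round} is the correlation rounding of Raghavendra and Tan \cite{RT}, and its use for prime factors is in the spirit of Tao's entropy decrement \cite{Tao}.

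Section \ref{sec:witt} sets up the descent. Section \ref{sec:bundles} counts the vector bundles and recalls the equidistribution of Hecke modifications. Section \ref{sec:sep} produces the randomness at one prime, and Section \ref{sec:LO} proves the Littlewood--Offord theorem. Section \ref{sec:dec} collects three probabilistic lemmas, and Section \ref{sec:main} proves the main theorem.

\subsection{Notations}

Throughout, $p\ge7$, $q$ is a power of $p$, and $d\ge3$ divides $p-1$. Put
$$r=p-1,\qquad e=r/d,\qquad K=\Fq(t).$$
A \emph{prime} is a monic irreducible $P\in\Fq[t]$. Its residue field $\bF_P$ has $|P|$ elements.

Let $\cO$ be the structure sheaf of $\mathbb P^1$. The ringed space $X=(\mathbb P^1,\cO^p)$ is again a projective line, with function field $K^p$ and uniformizer $P^p$ at $P$. A \emph{bundle} is a vector bundle $E$ on $X$, and $E_K$ is its generic fiber.

Given an integer $m\ge3$, put
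$$R=\bZ_p[\pi]/(\pi^2-p,\ \pi^m),\qquad N=p^{m+1},\qquad N'=p^2N.$$
Free $R$-modules may have infinite rank. A free submodule of an $R$-module is a direct summand. A bar denotes reduction modulo $\pi$, and $[x]$ is the Teichm\"uller Witt vector of $x$. Distances between probability laws are total variation distances.

\section{Witt vector sheaves of superelliptic curves}\label{sec:witt}

\subsection{Definitions}

Let $f\in K^\times$ and $y^d=f$. The line $yK$ is stable under $p$th powers, since $y^p=yf^e$. For a place $v$ of $K$, set $v(yh)=v(f)/d+v(h)$. Let $\cL_f\subset yK$ be the invertible $\cO$-module whose stalk at $v$ is defined by $v\ge0$. For $f\in\cF_n$ we have $\cL_f=y\,\cO(-\lceil n/d\rceil\infty)$.

The Witt vectors of length $m$ with all components in $\cL_f$ form a sheaf of groups $W_m\cL_f$, because the addition polynomials are isobaric and $p\equiv1\pmod d$. For $f\in\cF_n$ it is the summand of $W_m\cO_{C_f}$ on which $\mu_d$ acts by the Teichm\"uller character. It carries the componentwise $p$th power $F$ and the shift $V$, and $FV=VF=p$. Define
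$$\cW_f=W_m\cL_f/F^mW_m\cL_f,\qquad \cE_f=W_m\cL_f/(F-V)W_m\cL_f,\qquad E_f=\cL_f/F\cL_f.$$
Since $V^m=0$, we have $\cE_f=\cW_f/(F-V)\cW_f$. Also $E_f=\cW_f/\fm\cW_f$, where $\fm=(F,V)$.

The sheaf $\cW_f$ is a coherent module over $\cA=W_m(\cO^{p^m})$. If $\sigma$ is the Frobenius of $\cA$, then $Fa=\sigma(a)F$ and $aV=V\sigma(a)$. An \emph{isomorphism} between such sheaves, or between their stalks, is required to be $\cA$-linear and to commute with $F$ and $V$. The sheaves $\cW_f$ and $E_f$ embed in their generic stalks, because an element is integral if its $p$th power is. Thus $E_f$ is a bundle of rank $r$, and its Euler characteristic is $0$.

\begin{lemma}\label{lem:free}
Let $\pi$ act on $\cE_f$ by $V$. The stalks of $\cE_f$, and its sections over an affine open set, are free $R$-modules. Their reductions are the corresponding modules for $E_f$, and they embed in the generic stalk of $\cE_f$.
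\end{lemma}

\begin{proof}
On $\cE_f$ we have $V^2=VF=p$ and $\cE_f/\pi=E_f$. The operator $F-V$ preserves the $V$-filtration of $W_m\cL_f$ and acts on each graded piece by the injective map $F$. So if $i<m$ and $V^ix=(F-V)w+V^{i+1}x'$, then $w$ lies in the image of $V^i$ and $x_0=w_i^p$. Hence $\pi^i:\cE_f/\pi\to\pi^i\cE_f/\pi^{i+1}\cE_f$ is bijective, which gives freeness. The same argument applies on an affine open set, where $W_m\cL_f$ has no higher cohomology. The maps to the generic stalk are maps of free modules that are injective modulo $\pi$, so they are injective.
\end{proof}

\begin{lemma}\label{lem:finite}
For a fixed bundle $E$, the sheaves $\cW_f$ with $E_f\cong E$ fall into finitely many isomorphism classes.
\end{lemma}

\begin{proof}
Filter $\cW_f$ by powers of $V$ and then by powers of $F$. The $m^2$ graded pieces are copies of $E$, on which $\cA$ acts through prescribed powers of Frobenius. The groups $\Hom$ and $\operatorname{Ext}^1$ between coherent sheaves on a proper scheme over $\bZ/p^m$ are finite. So there are finitely many possibilities for the $\cA$-module $\cW$, and for the maps $F:\cW\to\sigma_*\cW$ and $V:\sigma_*\cW\to\cW$.
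\end{proof}

\subsection{Central zeros}

\begin{proposition}\label{prop:zero}
Let $f\in\cF_n$ with $n\ge1$. If $L(1/2,\chi_f)=0$, then the map $H^0(\cE_f)\to H^0(E_f)$ is nonzero.
\end{proposition}

\begin{proof}
The $L$-polynomials of the faithful characters of $\mu_d$ are Galois conjugate. They can be computed in crystalline cohomology \cite{KM}. So on the Teichm\"uller summand of $H^1_{\rm cris}(C_f)\otimes\mathbb Q$, the $q$-Frobenius has an eigenvalue $\pm\sqrt q$, and the sign is $+$ if $q$ is a square.

Let $c$ be the order of $x\mapsto x^{p^2}$ on $\Fq$. In both cases the linear operator $(F^2/p)^c$ has eigenvalue $1$. By Hilbert's Theorem 90, $F^2/p$ fixes a nonzero vector. This vector has slope $1/2$.

The part of slope less than $1$ is $H^1(C_f,W\cO)\otimes\mathbb Q$ \cite[II.3.5]{Illusie}. The module $H^1(C_f,W\cO)$ is finite free over $W(\Fq)$. On it $V$ is injective and topologically nilpotent, with cokernel $H^1(C_f,\cO)$ \cite{Serre58}. Since $F^2-p=F(F-V)$, the Teichm\"uller summand contains some $x\ne0$ with $Fx=Vx$. After dividing by a power of $V$, we may assume that $x$ has nonzero image in $H^1(\cL_f)$.

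Finally $H^0(W_m\cL_f)=0$, so $H^0(\cE_f)$ is the kernel of $F-V$ on $H^1(W_m\cL_f)$. Likewise $H^0(E_f)$ is the kernel of $F$ on $H^1(\cL_f)$. The image of $x$ is the required section.
\end{proof}

\subsection{Twists and markings}\label{subsec:twist}

From now on, all primes by which we twist have degree divisible by $d$. Let $P$ be such a prime, at which $f$ is a unit, and put $\varpi=[P^N]\in\cA_P$. Let $Z_P(f)$ be the image, in the generic stalk of $\cW_f$, of
$$\{(x_i)\in W_m(yK): v_P(x_i)\ge -Np^i/d\text{ for all }i\}.$$

\begin{definition}
Let $\cW$ be isomorphic to some $\cW_f$, with generic stalk $H$. A \emph{marking} of $\cW$ at $P$ is the image $Z\subset H$ of $Z_P(g)$ under an isomorphism $\cW_{g,P}\to\cW_P$, for some $g\in K^\times$ that is a unit at $P$.
\end{definition}

A marking is an $\cA_P$-module with
\begin{equation}\label{eq:sandwich}
\cW_P\subset Z\subset\varpi^{-1}\cW_P .
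\end{equation}
The length of $\varpi^{-1}\cW_P/\cW_P$ is bounded in terms of $p$ and $m$. So there are at most $|P|^{O(1)}$ markings.

For a bundle $E$ of rank $r$, let $\Gr(E,P)$ be the set of $e$-dimensional subspaces of the fiber $E_P/P^pE_P$. Put $\nu=(N-1)/d$, so that $\nu\equiv e\pmod p$. For $z\in\Gr(E,P)$, define the lattice
$$\Lambda(z)=P^{e-\nu-p}\,\{v\in E_P: v\bmod P^p\in z\}.$$
Let $E^z$ be the bundle obtained from $E$ by replacing $E_P$ with $\Lambda(z)$ and $E_\infty$ with $t^{-N\deg P/d}E_\infty$. It has the same degree as $E$.

The image of $Z_P(f)$ in $(E_f)_K$ is the image of $P^{-\nu}\cL_{f,P}$. This is $\Lambda(z_P(f))$, where $z_P(f)\in\Gr(E_f,P)$ is the image of $P^{p-e}\cL_{f,P}$. So every marking $Z$ of $\cW$ has a \emph{reduction} $z\in\Gr(\cW/\fm\cW,P)$.

\begin{lemma}\label{lem:twist}
Let $D$ be a product of distinct primes at which $f$ is a unit. There is an $\cA$-linear identification of the generic stalks of $\cW_{fD}$ and $\cW_f$ with the following properties.
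\begin{enumerate}
\item The operators $F$ and $V$ of $\cW_{fD}$ become $F_D=[D^{eN}]F$ and $V_D=[D^{-eN/p}]V$.
\item The stalk of $\cW_{fD}$ becomes $Z_P(f)$ at $P\mid D$, becomes $[t^{-N\deg D/d}]\cW_{f,\infty}$ at $\infty$, and becomes $\cW_{f,v}$ at all other places $v$.
\item If $fD$ is a unit at $P$, then $Z_P(fD)$ becomes $Z_P(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta^d=D$. Since $N\equiv1\pmod d$, multiplication by $[\vartheta^N]$ maps $W_m(yK)$ bijectively to $W_m(y\vartheta K)$. It respects the images of $F^m$ because $[\vartheta^N]=F^m[\vartheta^p]$. Part (1) follows from $F[x]=[x^p]F$ and $V[x^p]=[x]V$. The $i$th component is multiplied by $\vartheta^{Np^i}$, and comparing valuations gives (2) and (3).
\end{proof}

Now fix $D=P_1\cdots P_b$ and a sheaf $\cW\cong\cW_g$, where $g$ is a unit at each $P_i$. Write $H$ for its generic stalk and $E=\cW/\fm\cW$. Put
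$$\cV=H/(F_D-V_D)H.$$
Let $\cS\subset\cV$ be the intersection of the images of the stalks listed in Lemma \ref{lem:twist}(2), over the places not dividing $D$. These modules depend only on $\cW$ and $D$. They are the generic stalk of $\cE_{gD}$ and its module of sections away from $D$. By Lemma \ref{lem:free} they are free over $R$, and $\bar\cV=E_K$.

If $Z_i$ is any marking at $P_i$, with reduction $z_i$, then its image $Y_i\subset\cV$ is free with $\bar Y_i=\Lambda(z_i)$. This follows from the same two lemmas, applied at $P_i$. Consider
\begin{equation}\label{eq:T}
T:\cS\longrightarrow\bigoplus_{i=1}^b\cV/Y_i .
\end{equation}
The kernel and cokernel of $\bar T$ are $H^0$ and $H^1$ of the bundle $E^{z_1,\dots,z_b}$. They have equal dimensions.

We call $(Z_1,\dots,Z_b)$ \emph{singular} if $\ker T\not\subset\pi\cS$. Proposition \ref{prop:zero} says that if $gD$ is a squarefree polynomial, then
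\begin{equation}\label{eq:singular}
L(1/2,\chi_{gD})=0\quad\Longrightarrow\quad (Z_{P_1}(g),\dots,Z_{P_b}(g))\text{ is singular.}
\end{equation}

\subsection{Markings with the same reduction}

Keep $\cW$ and $D$ fixed, and let $P\mid D$. Let $Z,Z'$ be markings at $P$ with the same reduction $z$, and put $\Lambda=\Lambda(z)$. Their \emph{contact} is the largest $\tau\le m$ such that their images satisfy $Y\subset Y'+\pi^\tau\cV$. It is at least $1$. If $\tau\le2$, we define a nonzero additive map $\delta:\Lambda\to E_K/\Lambda$ by
$$x\equiv\pi^\tau\delta(\bar x)\pmod{Y'+\pi^{\tau+1}\cV}\qquad(x\in Y).$$
We call $\delta$ \emph{scalar} if it is multiplication by an element of $K^p$. We say that $Z$ and $Z'$ are \emph{separated} if $\tau\le2$ and $\delta$ is not scalar.

\begin{lemma}\label{lem:delta}\leavevmode
\begin{enumerate}
\item The map $\delta$ factors as $\Lambda/P^{N'}\Lambda\to P^{-N'}\Lambda/\Lambda$.
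\item If $\tau=1$, then $\delta$ is not scalar.
\item Not being separated is an equivalence relation on the markings with reduction $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both markings contain $\cW_P$, so $\delta$ kills $E_P\supset P^N\Lambda$. Both lie in $\varpi^{-1}Z$ by \eqref{eq:sandwich}. Use Lemma \ref{lem:twist} to identify $(Z,F_D,V_D)$ with a stalk $W_m\cL_P/F^m$, and put $G_B=[P^{-B}]W_m\cL_P$ for $B\ge0$.

If $x\in G_B$ maps into $\pi\cV$, then $x_0=u^p$ for some $u$, and both $F[u]$ and $V[u]$ lie in $G_B$. So $x-(F-V)[u]=Vx'$ with $x'\in G_{pB}$. Applying this $\tau$ times, starting from $B=N$, shows that the values of $\delta$ lie in $P^{-N'}\Lambda/\Lambda$.

(2) Lift $h\in\Lambda$ to $x\in Z$ and $x'\in Z'$, and write $x-x'=F_Da_1+V_Da_2$. Multiplying by $[\lambda^N]$ for $\lambda\in\cO_P$ gives
$$\delta(\lambda^Nh)=\lambda^{N/p}\bar a_1+\lambda^{Np}\bar a_2\quad\text{in }E_K/\Lambda .$$
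If $\delta$ is scalar, the left side equals $\lambda^N\delta(h)$. By continuity, the resulting identity holds for all $\lambda$ in the coefficient field $\bF_P$ of the completion of $\cO_P$. Since $\deg P\ge3$, the three characters $\lambda^{N/p},\lambda^N,\lambda^{Np}$ of $\bF_P^\times$ are distinct. So $\delta(h)=0$ for every $h$, a contradiction.

(3) By (2), two markings are not separated exactly when they agree modulo $\pi^2$ and differ modulo $\pi^3$ by a scalar map, possibly zero. These differences add.
\end{proof}

\section{Counting vector bundles}\label{sec:bundles}

\subsection{The distribution hypothesis}

\begin{definition}\label{def:H}
Let $f$ be uniform in $\cF_n$. We say that $(d,q)$ satisfies \emph{Hypothesis H} if the following hold.
\begin{enumerate}
\item For every $\epsilon>0$ there is a finite set $\cB$ of isomorphism classes of bundles such that $\Pr(E_f\notin\cB)\le\epsilon$ for all large $n$.
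\item For every bundle $E$ of rank $r$ there is a constant $C_E$ with the following property. Let $S$ be a finite set of primes, and let $z_P\in\Gr(E,P)$ for $P\in S$. Consider the event that $f$ is prime to $S$ and that some isomorphism $E_f\to E$ takes $z_P(f)$ to $z_P$ for all $P\in S$. For $n$ large in terms of $E$ and $S$, its probability is at most $C_E\prod_{P\in S}|\Gr(E,P)|^{-1}$.
\end{enumerate}
\end{definition}

The next proposition is the only place where we need $d=p-1$.

\begin{proposition}\label{prop:count}
Hypothesis H holds for $d=p-1$ and every power $q$ of $p$.
\end{proposition}

\begin{proof}
Here $e=1$. Let $c=\lceil n/r\rceil$ and $\cL=\cO(-c\infty)$. As a bundle on $X$, we have $\cL=\bigoplus_{i=1}^p\cO_X(a_i)$, where the $a_i$ differ by at most $1$ and $\sum(a_i+1)=1-c$. Write $E=\bigoplus_{j=1}^r\cO_X(b_j)$. We may assume that $E\cong E_f$ for some $f\in\cF_n$, so $\sum(b_j+1)=0$.

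An isomorphism $E_f\to E$ gives a surjection $\phi:\cL\to E$ with generic kernel $fK^p$. Since $f$ is squarefree, $\phi$ determines $f$ up to a constant factor. The existence of a surjection forces $b_j\ge\min_i a_i$, so $b_j-a_i\ge-1$ for all $i,j$. Therefore
$$\dim\Hom(\cL,E)=\sum_{i,j}(b_j-a_i+1)=r(c+p-1)=n+O_p(1),$$
uniformly in $E$. Each $f$ with $E_f\cong E$ gives $|\Aut E|$ different maps $\phi$. Hence $\Pr(E_f\cong E)\ll_q|\Aut E|^{-1}$. The sum of these bounds converges, since $|\Aut E|\ge q^{\max b_j-\min b_j}$. This proves (1).

For (2), the line $z_P$ must be spanned by $\phi(P^{p-1})$. The element $P^{p-1}$ is nonzero in the fiber $\cL/P^p\cL$. The $a_i$ tend to $-\infty$ with $n$, so for large $n$ the linear map
$$\Hom(\cL,E)\to\bigoplus_{P\in S}E_P/P^pE_P,\qquad\phi\mapsto(\phi(P^{p-1}))_P$$
is surjective. The proportion of maps $\phi$ that give the prescribed lines is thus $\prod(|P|-1)|P|^{-r}\le\prod|\Gr(E,P)|^{-1}$.
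\end{proof}

\subsection{Hecke modifications}

\begin{lemma}\label{lem:hecke}
Let $E$ be a bundle of rank $r$, let $Q$ be a prime, and let $M$ be an effective divisor on $X$ that avoids $Q$ and $\infty$. Let $z$ be uniform in $\Gr(E,Q)$. Consider the isomorphism class of $E^z$ together with its identification $E^z|_M=E|_M$. The distance between its law and the average of that law under $\SL(E|_M)$ is
$$\ll_q|\Aut E|^{1/2}\,q^{r^2\deg M/2}\,|Q|^{-1/2}.$$
\end{lemma}

\begin{proof}
This is the argument of \cite{COU}. We use the following case of \cite[Theorem 1.1]{Oh}. Let $k$ be a nonarchimedean local field of odd characteristic, with residue field of order $|Q|$, and let $r\ge3$. Take a unitary representation of $\GL_r(k)$ with no nonzero $\SL_r(k)$-fixed vector. Let $g$ be diagonal, with the largest and smallest valuations of its entries differing by $1$. Then $|\langle gv,w\rangle|\ll|Q|^{-1/2}$ for all spherical unit vectors $v,w$.

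Let $\mathcal X$ be the quotient of $\GL_r(K^p)\backslash\GL_r(\mathbb A_{K^p})$ by a central uniformizer at $\infty$. It has an invariant probability measure. Its points at level $M$ are bundles with a trivialization over $M$, up to twists by $\cO_X(\infty)$. The point $x$ given by $E$ has measure $\gg_q|\Aut E|^{-1}q^{-r^2\deg M}$.

Let $\phi$ be a function of level $M$ with $|\phi|\le1$, and let $\phi_0$ be $\phi$ minus its $\SL(E|_M)$-average. By strong approximation, a vector of $L^2(\mathcal X)$ fixed by $\SL_r$ of the completion at $Q$ is fixed by $\SL_r(\mathbb A_{K^p})$. So $\phi_0$ is orthogonal to all such vectors.

The mean of $\phi_0$ over the bundles $E^z$ is $(T_Q\phi_0)(x)$, where $T_Q$ is the normalized Hecke operator of an element $g$ as above. We have $\|T_Q\phi_0\|_2\ll|Q|^{-1/2}$. Dividing by the square root of the measure of $x$ gives the result.
\end{proof}

\section{Separation of markings}\label{sec:sep}

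\subsection{Lifts of a transvection}

We use the notation of Section \ref{subsec:twist}, with $P\mid D$. Let $\eta$ be an endomorphism of $E_P$ given in some basis by an off-diagonal matrix unit, so that $\eta^2=0$. The proportion of $z\in\Gr(E,P)$ with $\eta z\subset z$ is at most $2/|P|$.

An automorphism of $\cW_P$ commutes with $F_D$ and $V_D$. So it acts on $\cV$, permutes the markings, and preserves the relation of being separated.

\begin{lemma}\label{lem:serre}
Let $U$ be an automorphism of $\cW_P$ that induces $1+\eta$ on $E_P/P^{N'}E_P$. Let $Z$ be a marking whose reduction satisfies $\eta z\not\subset z$. Then $U^pZ$ and $Z$ have the same reduction and are separated.
\end{lemma}

\begin{proof}
The reductions agree because $(1+\eta)^p=1$. Put $\Theta=U-1$. Then
$$\Theta^2\cW_P\subset\fm\cW_P+\varpi^{p^2}\cW_P.$$
We have $\fm\varpi^{pj}\cW_P\subset\varpi^j\cW_P$ for $j\ge1$, and $\Theta$ commutes with $F$, $V$ and $\varpi$. So $\Theta^6$ and $p\Theta^2=FV\Theta^2$ both map $\cW_P$ into $\fm^3\cW_P+\varpi\cW_P$. Since $p\ge7$, the binomial theorem shows that $U^p-1-p\Theta$ does too. By \eqref{eq:sandwich},
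$$(U^p-1-p\Theta)Z\subset\fm^3H+\cW_P .$$
Each $F^iV^jH$ with $i+j=3$ is a submodule of $H$ over the generic stalk of $\cA$, and hence equals $F_D^iV_D^jH$. Thus $\fm^3H$ maps into $\pi^3\cV$. For $x\in Y$ we obtain
$$U^px\equiv\pi^2\Theta x\pmod{Y+\pi^3\cV},$$
and the reductions of $U^px$ and $x$ differ by an element of $E_P$.

So $U^pZ$ and $Z$ agree modulo $\pi^2$, and their difference modulo $\pi^3$ is $\eta:\Lambda\to E_K/\Lambda$. This map is nonzero because $\eta z\not\subset z$. It kills $P^{e-\nu}E_P$, which contains a primitive vector of $\Lambda$. So it is not scalar.
\end{proof}

\begin{proposition}\label{prop:sep}
There is $c=c(p)>0$ with the following property. Let $\cW$ and $\cW'$ be sheaves as in Section \ref{subsec:twist}, with reductions $E$ and $E'$. Let $P\mid D$ satisfy $|P|\ge1/c$, and let $Q\nmid D$ be a prime. Let $Z$ be a random marking of $\cW$ at $P$. Let
$$\Gamma:(\cW_P,F_Q,V_Q)\to(\cW'_P,F,V)$$
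be a random isomorphism, independent of $Z$, and let $\gamma:E_P/P^{N'}\to E'_P/P^{N'}$ be the induced map. Assume that
\begin{itemize}
\item the reduction of $Z$ is within $c$ of uniform on $\Gr(E,P)$, and
\item $\gamma$ is within $c$ of uniform on the isomorphisms of some fixed determinant.
\end{itemize}
Take two copies of the marking $\Gamma Z$ that have the same reduction and are conditionally independent given it. Then they are separated with probability at least $c$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:twist}, $\Gamma Z$ is a marking of $\cW'$. Suppose that the probability is less than $c$. For each $z'\in\Gr(E',P)$, let $\Psi(z')$ be a most likely class of $\Gamma Z$, in the sense of Lemma \ref{lem:delta}(3), given that the reduction is $z'$. Then $\Gamma Z\in\Psi(\gamma z)$ with probability greater than $1-c$.

Call a value of $\Gamma$ good if, given that value, this holds with probability at least $1-\sqrt c$. Then $\Gamma$ is good with probability at least $1-\sqrt c$. For small $c$, the good values induce more than half of all $\gamma$ of the given determinant. So there are good $\Gamma_1,\Gamma_2$ with $\gamma_2=(1+\eta)\gamma_1$, where $\eta$ is a matrix unit on $E'_P$ as above. The map $U=\Gamma_2\Gamma_1^{-1}$ is an automorphism of $\cW'_P$, and
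$$U\Psi(z')=\Psi((1+\eta)z')$$
for all but a proportion $3\sqrt c$ of the $z'$. Iterating $p$ times gives $U^p\Psi(z')=\Psi(z')$ for all but a proportion $3p\sqrt c$. By Lemma \ref{lem:serre}, this equality holds for a proportion at most $2c$. For small $c$ this is a contradiction.
\end{proof}

\subsection{Detecting a non-scalar map}

Let $\omega$ be the canonical bundle of $X$. Write $\Res$ for the residue at $P$ followed by the trace to $\bF_p$.

\begin{lemma}\label{lem:detect}
Let $|P|\ge100$, let $\Lambda$ be a lattice of rank $r$ at $P$, and let $\delta:\Lambda/P^{N'}\Lambda\to P^{-N'}\Lambda/\Lambda$ be additive and not scalar. Let $v\in\Lambda$ and $w\in\Lambda^\vee\otimes\omega$ be primitive, with $\langle v,w\rangle=0$. For $g$ uniform in $\SL(\Lambda/P^{N'}\Lambda)$,
$$\Pr\bigl(\Res\langle\delta(gv),gw\rangle\ne0\bigr)\ge1/25 .$$
\end{lemma}

\begin{proof}
Since $r\ge3$, the pair $(gv,gw)$ is uniform among orthogonal primitive pairs modulo $P^{N'}$. Let $\mathcal N\subset\Lambda/P^{N'}\Lambda$ be the set of primitive $u$ such that $\delta(u)=\lambda_uu$ for some scalar $\lambda_u$.

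Suppose that $\mathcal N$ has density at least $9/10$, and fix $u_0\in\mathcal N$. For more than half of all $u$, both $u$ and $u+u_0$ lie in $\mathcal N$, and $u,u_0$ are independent in the fiber. For these $u$, additivity gives $\delta(u)=\lambda_{u_0}u$. The solutions of this equation form a subgroup, so $\delta$ is scalar, a contradiction.

Hence $gv\notin\mathcal N$ with probability at least $9/100$. For such a value $u$ of $gv$, the functional $\Res\langle\delta(u),\cdot\rangle$ is nonzero on $u^\perp$. It is then nonzero on at least half of the primitive vectors of $u^\perp$.
\end{proof}

\section{A Littlewood--Offord theorem for $p$-adic determinants}\label{sec:LO}

\begin{proposition}\label{prop:LO}
Given $a_0\ge1$ and $\epsilon>0$, there are $m\ge3$ and $L\ge1$ with the following property. Let
$$T(x)=T_0+\sum_{i=1}^bx_i\pi^{\tau_i}B_i,\qquad x\in\{0,1\}^b,\quad\tau_i\ge1,$$
where $T_0$ and the $B_i$ are maps between two fixed free $R$-modules. Suppose that $\ker\bar T_0$ and $\coker\bar T_0$ have the same $\bF_p$-dimension $a\le a_0$. Suppose also that for all nonzero $v\in\ker\bar T_0$ and $w\in(\coker\bar T_0)^\vee$, at least $L$ indices $i$ satisfy $\tau_i\le2$ and $w(\bar B_iv)\ne0$. Then at most $\epsilon2^b$ points $x$ have a vector in $\ker T(x)$ that is nonzero modulo $\pi$.
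\end{proposition}

\begin{proof}
\emph{Reduction to a matrix.} We may assume that $a\ge1$. Write $T(x)$ in blocks $T_{jk}$, with $T_{11}$ of size $a\times a$, with $T_{22}$ invertible, and with the blocks other than $T_{22}$ divisible by $\pi$. Put
$$S(x)=T_{11}-T_{12}T_{22}^{-1}T_{21}.$$
At the points to be counted, $\det S(x)=0$ in $R$.

The matrix $S(x)$ is a polynomial in the $\pi^{\tau_i}x_i$. So $S(x)=\sum_IS_I\prod_{i\in I}x_i$, where
\begin{equation}\label{eq:coeff}
\pi^{\sum_{i\in I}\tau_i}\mid S_I,\qquad S_{\{i\}}\equiv\pi^{\tau_i}\beta_i\pmod{\pi^{\tau_i+1}},
\end{equation}
and $\beta_i:\ker\bar T_0\to\coker\bar T_0$ is induced by $B_i$. In particular $S$ has degree less than $m$. Fixing some of the variables gives a system of the same form, so \eqref{eq:coeff} persists.

There are at most $2p^{a^2}$ types $(\tau_i,\beta_i)$ with $\tau_i\le2$. Let $(\tau^{(c)},\beta^{(c)})$, for $1\le c\le h$, be the types that occur at least $L/(2p^{a^2})$ times. By hypothesis,
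\begin{equation}\label{eq:types}
\text{for all nonzero $v,w$ there is a $c$ with }w(\beta^{(c)}v)\ne0 .
\end{equation}
Fix the variables of all other types arbitrarily.

\emph{Symmetrization.} Call the coefficients of degree $k$ symmetric if $S_I$, for $|I|=k$, depends only on the number of indices of each type in $I$. Suppose that this holds in all degrees greater than $k$. By Ramsey's theorem, we can choose many variables of each type among which it also holds in degree $k$. Fix the other variables arbitrarily. This changes each coefficient of degree at least $k$ by a sum of coefficients of higher degree. So symmetry holds in all degrees at least $k$.

Apply this for $k=m-1,\dots,1$. Given $L'$, and for $L$ large in terms of $a,m,L'$, we obtain a partition of $\{0,1\}^b$ into subcubes with $L'$ free variables of each type. On each subcube,
\begin{equation}\label{eq:mahler}
S=\sum_{\mathbf k}S_{\mathbf k}\prod_{c=1}^h\binom{j_c}{k_c},
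\end{equation}
where $j_c$ is the sum of the free variables of type $c$. The coefficients satisfy
\begin{equation}\label{eq:coeff2}
\pi^{\sum_ck_c\tau^{(c)}}\mid S_{\mathbf k},\qquad S_{\mathbf e_c}\equiv\pi^{\tau^{(c)}}\beta^{(c)}\pmod{\pi^{\tau^{(c)}+1}} .
\end{equation}
As $L'\to\infty$, the vector $\mathbf j$ becomes equidistributed in $\bZ_p^h$.

\emph{Analytic functions.} Lift the coefficients to $\bZ_p[\sqrt p]$, and now allow infinite series \eqref{eq:mahler} that satisfy \eqref{eq:coeff2}. It suffices to show that the Haar measure $\mu_m(S)$ of
$$\{\mathbf j\in\bZ_p^h:\pi^m\mid\det S(\mathbf j)\}$$
tends to $0$ as $m\to\infty$, uniformly in $S$. We can then choose $m$, then $L'$, then $L$. There are finitely many lists of types. For each list the series form a compact set, on which the $\mu_m$ are continuous and decrease with $m$. By Dini's theorem, it is enough to treat a single $S$.

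The $\pi$-adic valuation of $k!$ is at most $k/3$. So $S$ is a power series that converges on $\bZ_p^h$, and the zero set of $\det S$ has measure $0$ unless $\det S$ vanishes identically. From \eqref{eq:coeff2} and the identity
$$\frac{d}{dj}\binom jk=\sum_{i=1}^k\frac{(-1)^{i-1}}i\binom j{k-i}$$
we get $\partial S/\partial j_c\equiv\pi^{\tau^{(c)}}\beta^{(c)}$ modulo $\pi^{\tau^{(c)}+1}$ at every point.

Suppose that $\det S$ vanishes identically, and take a point where the rank of $S$ is maximal. Choose primitive vectors with $Sv=0$ and $wS=0$ at that point. The rank is constant nearby, so $w(\partial S/\partial j_c)v=0$ for every $c$. Then $\bar w(\beta^{(c)}\bar v)=0$ for every $c$, contrary to \eqref{eq:types}.
\end{proof}

\section{Decoupling the prime factors}\label{sec:dec}

In this section $\mathbf H$ denotes Shannon entropy and $\mathbf I$ denotes mutual information.

\begin{lemma}\label{lem:TK}
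Let $\mathcal P$ be a finite set of primes, and suppose that $\lambda=\sum_{P\in\mathcal P}|P|^{-1}\ge1$. Choose $P\in\mathcal P$ with probability $1/(\lambda|P|)$, and then choose $f$ uniformly in $\cF_{n-\deg P}$. For large $n$, the law of $fP$ is within $O(\lambda^{-1/2})$ of uniform on $\cF_n$.
\end{lemma}

\begin{proof}
We have $|\cF_{n-k}|=q^{-k}|\cF_n|$ for $n-k\ge2$. So a given $g\in\cF_n$ occurs with probability $\omega_{\mathcal P}(g)/(\lambda|\cF_n|)$, where $\omega_{\mathcal P}(g)$ counts its prime factors in $\mathcal P$. As $n\to\infty$, the events $P\mid g$ become independent, with probabilities $1/(|P|+1)$. Thus $\omega_{\mathcal P}$ has mean $\lambda+O(1)$ and variance $O(\lambda)$.
\end{proof}

\begin{lemma}\label{lem:unif}
Let $\xi$ be a random variable with at most $\exp(h)$ values. Let $A_1,\dots,A_J$ take values in finite sets $\Omega_j(\xi)$. Suppose that each value of $(\xi,A_1,\dots,A_J)$ has probability at most $C\prod_j|\Omega_j(\xi)|^{-1}$. Then, on average over $j$ and $\xi$, the law of $A_j$ given $\xi$ is within $\sqrt{(h+\log C)/J}$ of uniform on $\Omega_j(\xi)$.
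\end{lemma}

\begin{proof}
We have
$$\sum_j\mathbf H(A_j\mid\xi)\ge\mathbf H(\xi,A_1,\dots,A_J)-h\ge\sum_j\mathbb E\log|\Omega_j(\xi)|-\log C-h .$$
Now apply the inequalities of Pinsker and Jensen.
\end{proof}

\begin{lemma}\label{lem:round}
Let $I_1,\dots,I_b$ be finite sets. Let $A_P$, for $P\in\bigcup I_i$, and $A'$ be random variables with at most $\exp(h)$ values each. Independently of them, choose $j$ uniformly in $\{0,\dots,J-1\}$, choose $j$ independent uniform tuples in $\prod I_i$, and choose one more such tuple $(P_1,\dots,P_b)$. Let $\xi$ be the list of the $A_P$ for $P$ in the first $j$ tuples. On average over these choices and over $\xi$, the law of $(A_{P_1},\dots,A_{P_b},A')$ given $\xi$ is within $b\sqrt{h/J}$ of the product of its marginals.
\end{lemma}

\begin{proof}
Put $B_i=(A_{P_{i+1}},\dots,A_{P_b},A')$. The relative entropy of the joint law with respect to the product has mean $\sum_i\mathbb E\,\mathbf I(A_{P_i};B_i\mid\xi)$. Write $\xi_j$ for the list obtained from $j$ tuples. The index $P_i$ has the same law as the $i$th entry of the next tuple, so
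$$\mathbb E\,\mathbf I(A_{P_i};B_i\mid\xi_j)\le\mathbb E\,\mathbf H(B_i\mid\xi_j)-\mathbb E\,\mathbf H(B_i\mid\xi_{j+1}).$$
The sum over $j$ telescopes and is at most $bh$. So the mean relative entropy is at most $b^2h/J$, and Pinsker's inequality applies.
\end{proof}

\section{Nonvanishing at the central point}\label{sec:main}

We first state the result with Hypothesis H as an assumption.

\begin{theorem}\label{thm:main}
Let $p\ge7$, let $d\ge3$ divide $p-1$, and let $q$ be a power of $p$. If $(d,q)$ satisfies Hypothesis H, then the proportion of $g\in\cF_n$ with $L(1/2,\chi_g)=0$ tends to $0$.
\end{theorem}

\begin{proof}
\emph{Step 1: parameters.} Let $0<\epsilon<1/4$. Choose $\cB$ as in Definition \ref{def:H}(1), and let $a_0\ge1$ bound $\dim_{\bF_p}H^0(E)$ for $E\in\cB$. Take $m$ and $L$ from Proposition \ref{prop:LO}. Let $b$ be large in terms of these data, as required in Step 6. By Lemma \ref{lem:finite}, we can fix finitely many representatives for the sheaves $\cW_f$ with $E_f\in\cB$.

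Let $\kappa$ be a further parameter. The symbol $o(1)$ refers to the limit in which first $n\to\infty$ and then $\kappa\to\infty$. Implied constants do not depend on $n$ or $\kappa$.

\emph{Step 2: extracting primes.} Apply Lemma \ref{lem:TK} a total of $b+1$ times, using primes of degree divisible by $d$ in the ranges
$$\deg P_1,\dots,\deg P_{b-1}\in[\kappa,\kappa^2],\qquad\deg P_b\in[\kappa^3,\kappa^4],\qquad\deg Q\in[\kappa^{20},\kappa^{21}].$$
In each range $\lambda\gg\log\kappa$. So, up to $o(1)$, a uniform $g\in\cF_n$ has the form $fQD$ with $D=P_1\cdots P_b$. Given the degrees of the primes, $f$, $Q$ and the $P_i$ are independent and uniform. The degrees are distinct with probability $1-o(1)$.

Each of the bundles $E_f$, $E_{fQ}$, $E_{fQD}$ lies outside $\cB$ with probability at most $\epsilon+o(1)$. With probability $1-O(1/\kappa)$, no prime factor of $f$ has one of the $b+1$ chosen degrees.

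Fix distinct degrees. Condition $f$ on having no such factor and on $E_f\in\cB$; this event has probability at least $1/2$. We will show, uniformly in the degrees, that
\begin{equation}\label{eq:goal}
\Pr\bigl(L(1/2,\chi_{fQD})=0,\ E_{fQ}\in\cB,\ E_{fQD}\in\cB\bigr)\le2\epsilon+o(1).
\end{equation}
The upper density of central zeros is then at most $5\epsilon$, which proves the theorem.

\emph{Step 3: the markings of $f$.} For each $f$, choose an isomorphism from $\cW_f$ to its representative $\cW$. For each prime $P$ of one of the chosen degrees, let $Z_P$ be the image of $Z_P(f)$, and let $z_P$ be its reduction.

Given $\cW$ and $Q$, apply Lemma \ref{lem:round} with $A_P=Z_P$, $A'=Z_Q$, $h=O(\kappa^{21})$ and $J=\kappa^{22}$. Here $I_i$ is the set of primes of the degree of $P_i$. Include $\cW$ in the resulting variable $\xi$. On average, the markings $Z_{P_1},\dots,Z_{P_b},Z_Q$ are within $o(1)$ of being independent given $\xi$.

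For fixed auxiliary tuples, $\xi$ has $\exp(O(\kappa^{26}))$ values. There are $\gg q^\kappa/\kappa$ primes of each chosen degree. Apply Lemma \ref{lem:unif} to all primes of one such degree, using Definition \ref{def:H}(2). On average, each of $z_{P_1},\dots,z_{P_b},z_Q$ is within $o(1)$ of uniform given $\xi$.

\emph{Step 4: the twist by $Q$.} Fix $Q$ and $\xi$, and let $E=\cW/\fm\cW$. By Lemma \ref{lem:twist}, the marking $Z_Q$ determines a copy of $\cW_{fQ}$ inside the generic stalk of $\cW$. Its reduction is $E^{z_Q}$. Call $Z_Q$ \emph{usable} if $E^{z_Q}\in\cB$ and the conditional probability of $z_Q$ is at most $2/|\Gr(E,Q)|$. By Step 3, the second condition fails with average probability $o(1)$.

For each usable $Z_Q$, choose an isomorphism $\Gamma$ from this copy to its representative $\cW'$. Let $E'=\cW'/\fm\cW'$, and let $\gamma:E^{z_Q}\to E'$ be the induced map. For $P\ne Q$, write $\Gamma_P$ for the map $\cW_P\to\cW'_P$ modulo $\varpi^{p^2}$. It has $|P|^{O(1)}$ possible values. It determines the map $\gamma_P$ induced by $\gamma$ modulo $P^{N'}$. Together with $Z_P$, it determines $\Gamma Z_P$, by \eqref{eq:sandwich}.

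Apply Lemma \ref{lem:round} to the $\Gamma_P$, with $A'$ constant, $h=O(\kappa^4)$ and $J=\kappa^5$. Use new auxiliary tuples and the same final tuple $(P_1,\dots,P_b)$. We apply the lemma conditionally on usability, on $\cW'$, and on the generic determinant of $\gamma$. That determinant has at most $q-1$ values for each $\cW'$, because its divisor is prescribed. Include all of these data in the resulting variable $\xi'$, which has $\exp(O(\kappa^9))$ values. If $Z_Q$ is not usable, give $\xi'$ and all $\Gamma_P,\gamma_P$ one dummy value.

Let $S$ be any set of $\kappa^{10}$ primes of the degree of $P_i$. Let $M$ be the divisor on $X$ cut out by $\prod_{P\in S}P^{N'}$. Then $\deg M=O(\kappa^{14})$, while $\deg Q\ge\kappa^{20}$. So the error in Lemma \ref{lem:hecke} is less than $|\SL(E|_M)|^{-1}$. An $\SL(E|_M)$-invariant law gives mass at most $|\Aut E'|/|\SL(E|_M)|$ to $E'$ with a given identification over $M$. Hence every usable value of $(\xi',(\gamma_P)_{P\in S})$ has probability $O(|\SL(E|_M)|^{-1})$.

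Apply Lemma \ref{lem:unif} and average over $S$. On average, the law of $\gamma_{P_i}$ given $(\xi,\xi')$ is within $o(1)$ of uniform on the isomorphisms of the prescribed determinant.

\emph{Step 5: an independent model.} Given $\xi$, the variables $\xi'$ and $\Gamma_{P_i}$ are functions of $Z_Q$. So Steps 3 and 4 show that, on average, the $2b$ variables $Z_{P_i},\Gamma_{P_i}$ are within $o(1)$ of being independent given $(\xi,\xi')$.

Discard an event of probability $o(1)$. Then fix the primes, the auxiliary tuples, $\xi$, and a usable value of $\xi'$, such that all the distances above are $o(1)$. At a further cost of $o(1)$, replace the joint law of the $2b$ variables by the product of its marginals.

The markings $Z_i'=\Gamma_{P_i}Z_{P_i}$ of $\cW'$ are now independent. Their reductions $z_i'$ are within $o(1)$ of uniform. Put $E''=(E')^{z'_1,\dots,z'_b}$. By \eqref{eq:singular} and Lemma \ref{lem:twist}(3), it suffices to bound the probability that $E''\in\cB$ and $(Z'_1,\dots,Z'_b)$ is singular.

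Sample $Z'_i$ as follows. Choose $z_i'$, then two conditionally independent markings $Z_i^0,Z_i^1$ with that reduction, and then a fair bit $x_i$. Put $Z_i'=Z_i^{x_i}$. Let $\tau_i$ be the contact of $Z_i^0$ and $Z_i^1$, and let $\delta_i$ be their difference map when $\tau_i\le2$. By Proposition \ref{prop:sep}, the pairs are separated independently, each with probability at least $c$.

\emph{Step 6: many indices detect each pair.} By Serre duality, the $\bF_p$-dual of $H^1(E'')$ is $H^0(E''^\vee\otimes\omega)$. Let $v\in H^0(E'')$ and $w\in H^0(E''^\vee\otimes\omega)$ be nonzero. Say that $i<b$ \emph{detects} $(v,w)$ if the $i$th pair is separated and $\Res_{P_i}\langle\delta_i(v),w\rangle\ne0$.

Condition on all $Z_i^0,Z_i^1$ with $i<b$, and put $\Lambda_i=\Lambda(z_i')$. By Lemma \ref{lem:delta}(1), detection depends only on the bundle $E''$ and its identifications with $\Lambda_i$ modulo $P_i^{N'}$ for $i<b$.

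Apply Lemma \ref{lem:hecke} to the bundle $(E')^{z'_1,\dots,z'_{b-1}}$ and the prime $P_b$. This bundle has $q^{O(\kappa^2)}$ automorphisms, the level has degree $O(\kappa^2)$, and $\deg P_b\ge\kappa^3$. So, at a cost of $o(1)$, we may compose the identifications with independent uniform elements of the groups $\SL(\Lambda_i/P_i^{N'}\Lambda_i)$.

Suppose that $E''\in\cB$. There are at most $p^{2a_0}$ pairs $(v,w)$. The zero divisors of $v$ and $w$ have bounded degree, so both are primitive at every $P_i$. Also $\langle v,w\rangle\in H^0(\omega)=0$. By Lemma \ref{lem:detect}, the separated indices $i<b$ detect $(v,w)$ independently, each with probability at least $1/25$.

Choose $b$ large in terms of $c,a_0,L,\epsilon$. The probability that $E''\in\cB$ and that some pair is detected by fewer than $L$ indices is then at most $\epsilon+o(1)$.

\emph{Step 7: conclusion.} Fix all the $Z_i^0,Z_i^1$, and suppose that $E''\in\cB$ and that every pair is detected at least $L$ times. Let $Y_i^0,Y_i^1\subset\cV$ be their images, and choose a complement $C_i$ of $Y_i^0$. It is also a complement of $Y_i^1$, since the two have the same reduction.

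The map \eqref{eq:T} becomes $T(x):\cS\to\bigoplus C_i$, whose $i$th component is the projection along $Y_i^{x_i}$. The two projections onto $C_i$ differ by $\pi^{\tau_i}B_i$ for some $B_i$. When $\tau_i\le2$, the restriction of $\bar B_i$ to $\Lambda(z_i')$ is $\delta_i$. So $T(x)$ satisfies the hypotheses of Proposition \ref{prop:LO}. The markings are therefore singular for at most a proportion $\epsilon$ of the points $x$. This proves \eqref{eq:goal}.
\end{proof}

\begin{corollary}[Restatement of Theorem \ref{thm:intro}]\label{cor:main}
Let $p\ge7$, let $d=p-1$, and let $q$ be a power of $p$. The proportion of $f\in\cF_n$ with $L(1/2,\chi_f)=0$ tends to $0$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:main} with Proposition \ref{prop:count}.
\end{proof}

\end{document}
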